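# Regularizing operators exist for all symmetrizable Kac–Moody algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Styrkas, Tarasov and Varchenko constructed regularizing operators for $\mathfrak{sl}_3$ and conjectured that they exist for every finite-dimensional simple Lie algebra. We construct them for every irreducible integrable highest weight module over every symmetrizable Kac–Moody algebra, with the smallest possible degrees. The main step is a cohomology vanishing theorem previously known in finite and affine type. It also shows that Lusztig's $t$-analogue of weight multiplicity has nonnegative coefficients at every dominant weight of such a module. We also prove the other conjecture of Styrkas, Tarasov and Varchenko, on a Weyl group action preserving the Shapovalov form, and its quantum version, conjectured by Berenstein, Greenstein and Li.

## 1. Results

### 1.1. Definitions

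Let $\mathfrak g=\mathfrak n^-\oplus\mathfrak h\oplus\mathfrak n$ be a complex symmetrizable Kac–Moody algebra with Chevalley generators $e_i,f_i,h_i$, simple roots $\alpha_i$, positive roots $\Delta^+$ and Weyl group $W$. Fix an invariant form with $(\alpha_i,\alpha_i)\in2\mathbb Z_{>0}$ and a weight $\rho$ with $\rho(h_i)=1$. Put $\mathfrak b=\mathfrak h\oplus\mathfrak n$ and $w\cdot\lambda=w(\lambda+\rho)-\rho$. Let $R=\mathbb C[\mathfrak h^*]$, with fraction field $\mathbb K$.

Throughout, $U$ is the irreducible module with dominant integral highest weight $\Lambda$. A *weight of $U$* is a $\mu$ with $U[\mu]\neq0$.

Let $M_\lambda$ be the Verma module with highest weight vector $\mathbf 1_\lambda$. For generic $\lambda$ and $u\in U[\mu]$ there is a unique singular vector of weight $\lambda+\mu$ of the form
$$\operatorname{Sing}(\mathbf 1_\lambda\otimes u)=\mathbf 1_\lambda\otimes u+\text{(terms of lower weight in }M_\lambda)\ \in M_\lambda\otimes U .$$
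It is rational in $\lambda$ and defines an intertwiner $M_{\lambda+\mu}\to M_\lambda\otimes U$. We call $u$ its *leading coefficient*. Put
$$E_\mu=\{v\in U[\mu]\otimes R:\ \operatorname{Sing}(\mathbf 1_\lambda\otimes v(\lambda))\text{ is polynomial in }\lambda\}.$$

An *$i$-string* is a sequence $f_i^{(k)}v=f_i^kv/k!$, $0\le k\le n$, where $v\ne0$ is a weight vector with $e_iv=0$ and $h_iv=nv$. In the normalization of [STV], the dynamical Weyl group is generated by
$$A_i(\lambda)f_i^{(k)}v=\frac{p_{n-k}(-x)}{p_k(x)}\,f_i^{(n-k)}v,\qquad x=(\lambda+\rho)(h_i),\qquad p_k(x)=\prod_{j=1}^k(j-x).\tag{1}$$
These operators extend to a cocycle, $A_{ww'}(\lambda)=A_w(w'\cdot\lambda)A_{w'}(\lambda)$; see Section 2. The operators $\bar w=A_w(-\rho)$ form a representation of $W$, with $\bar s_if_i^kv=f_i^{n-k}v$.

For a weight $\mu$ of $U$, put
$$D_\mu=\prod_{\alpha\in\Delta^+}\prod_{k\ge1}\chi_{\alpha,k}^{\ \ell_\mu(\alpha,k)},\qquad \chi_{\alpha,k}(\lambda)=2(\lambda+\rho,\alpha)-k(\alpha,\alpha),$$
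$$\ell_\mu(\alpha,k)=\begin{cases}\min(\dim U[\mu],\ \dim U[\mu+k\alpha]),&\alpha\text{ real},\\ \operatorname{mult}(\alpha)\,\dim U[\mu+k\alpha],&\alpha\text{ imaginary}.\end{cases}$$
The product is finite. For dominant $\mu$, $\mathfrak{sl}_2$-theory gives $\ell_\mu(\alpha,k)=\operatorname{mult}(\alpha)\dim U[\mu+k\alpha]$ for all $\alpha$.

Following [STV], a *regularizing operator* is a family $N(\lambda)$ such that:

- **(R1)** $N=\bigoplus_\mu N_\mu$ with $N_\mu\in\operatorname{End}U[\mu]\otimes R$.
- **(R2)** $\det N_\mu$ is a nonzero constant multiple of $D_\mu$.
- **(R3)** $a_w=N(w\cdot\lambda)^{-1}A_w(\lambda)N(\lambda)$ is independent of $\lambda$ for every $w\in W$.
- **(R4)** $\operatorname{Sing}(\mathbf 1_\lambda\otimes N(\lambda)u)$ is polynomial in $\lambda$ for every $u\in U$.

*Remark on (R2).* The product is printed in [STV] over $k\geq0$, with exponent $\dim U[\mu+k\alpha]$ for all $\mu$. The examples there use $k\ge1$. For nondominant $\mu$ the printed exponent also needs correcting. In the adjoint representation of $\mathfrak{sl}_3$, the printed products for $\mu=\pm\alpha_1$ have degrees differing by $3$, whereas (1) and (R3) force a difference of $2$. Lemma 8 shows that our formula is the one forced by (R3) and the formula for dominant weights.

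Lusztig's $t$-analogue of weight multiplicity is the coefficient
$$m_\Lambda^\mu(t)=[e^\mu]\ \operatorname{ch}U\prod_{\alpha\in\Delta^+}\left(\frac{1-e^{-\alpha}}{1-te^{-\alpha}}\right)^{\operatorname{mult}(\alpha)}.\tag{2}$$

### 1.2. Previous results

**Regularizing operators.** Styrkas, Tarasov and Varchenko [STV] proved existence for $\mathfrak{sl}_2$ and $\mathfrak{sl}_3$, and conjectured it for all finite-dimensional simple $\mathfrak g$.

The strongest later result I know is that of Ginzburg and Riche [GR], for finite-dimensional $\mathfrak g$. They identify a graded version of $E_\mu$ with the equivariant cohomology of a costalk on the affine Grassmannian, so it is free. They also construct Weyl group symmetries of these modules without poles. For $\mu=0$ in finite type, closely related results are in [PRV, KNV]. I have not found the conjecture itself settled in the literature, or a Kac–Moody version of these results.

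**Positivity.** For a dominant weight $\mu$ of $U$, the coefficients of (2) are nonnegative in finite type [Lu], and the corresponding vanishing theorem is due to Broer [Br]. Viswanath [Vi] identified (2) with Kostka–Foulkes polynomials for all symmetrizable $\mathfrak g$. Slofstra [Sl] proved vanishing and positivity in affine type. In indefinite type he proved them under the assumption that $\Lambda-\mu$ has affine support.

**String reversal.** Define
$$\sigma_i\,f_i^{(k)}v=f_i^{(n-k)}v$$
on every $i$-string. These are the operators $\tilde s_i$ of [STV]. They preserve the Shapovalov form, and [STV, Section 4] conjectures that they define a representation of $W$. Berenstein, Greenstein and Li [BGL] made the same conjecture for $U_q(\mathfrak g)$, with $q$-divided powers. They proved it for commuting reflections and for modules whose nonzero weights have multiplicity one.

### 1.3. New results

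In all three theorems, $\mathfrak g$ is an arbitrary symmetrizable Kac–Moody algebra.

**Theorem A.** *The module $U$ has a regularizing operator $N$ with $a_w=\bar w$ for all $w$, and with the following further properties.*

1. *The columns of $N_\mu$ form an $R$-basis of $E_\mu$.*
2. *The polynomial family of maps $u\mapsto\operatorname{Sing}(\mathbf 1_\lambda\otimes N(\lambda)u)$ gives, at every $\lambda\in\mathfrak h^*$, an injection*
$$U[\mu]\longrightarrow\operatorname{Hom}_{\mathfrak g}(M_{\lambda+\mu},M_\lambda\otimes U).$$
*If $\mu$ is a dominant weight of $U$, it is a bijection at every $\lambda$.*
3. *Let $\mu$ be a dominant weight of $U$. Then $m_\Lambda^\mu(t)=t^{d_1}+\dots+t^{d_r}$ with $d_1\le\dots\le d_r$, and $U[\mu]$ has a basis $u_1,\dots,u_r$ such that*
$$\deg N(\lambda)\bar wu_j=d_j+\operatorname{ht}(\mu-w\mu)\qquad(w\in W).$$
*These degrees are minimal: any $r$ elements of $E_{w\mu}$ that are independent over $R$, listed by increasing degree, have at least these degrees.*

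Direct sums give regularizing operators for reducible modules. In particular, the existence conjecture of [STV] holds.

**Theorem B.** *If $\mu$ is a dominant weight of $U$, then*
$$H^k\big(\mathfrak n,\ S^p(\mathfrak g/\mathfrak b)\otimes U\big)[\mu]=0\qquad(k>0,\ p\ge0).$$
*Consequently,*
$$m_\Lambda^\mu(t)=\sum_{p\ge0}t^p\dim\big(S^p(\mathfrak g/\mathfrak b)\otimes U\big)^{\mathfrak n}[\mu]$$
*has nonnegative coefficients.*

Cochains are formed with the graded dual $\mathfrak n^*$, so the complex in weight $\mu$ is finite-dimensional.

The condition $U[\mu]\neq0$ cannot be dropped. In rank two with $a_{12}=a_{21}\le-2$, the weight $\mu=-\alpha_1-\alpha_2$ is dominant and $m_0^\mu(t)=t^2-t$.

**Theorem C.** *The assignment $s_i\mapsto\sigma_i$ defines a representation of $W$ on every integrable highest weight module over $\mathfrak g$, and over $U_q(\mathfrak g)$ for transcendental $q$.*

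The proof of Theorem B uses the Laplacian of Teleman [Te], Fishel–Grojnowski–Teleman [FGT] and Slofstra [Sl]. In indefinite type one of its terms can be negative. The new estimate, in Section 4, bounds that term using the fact that all weights of $U$ lie below $\Lambda$. Sections 5 and 6 deduce Theorem A. Theorem C is independent of these arguments and is proved first.

## 2. The dynamical Weyl group and Theorem C

Let $q\in\mathbb C^*$ be $1$ or transcendental, and fix $\log q$. Put $q_i=q^{(\alpha_i,\alpha_i)/2}$ and $[z]_i=(q_i^z-q_i^{-z})/(q_i-q_i^{-1})$, with $[z]_i=z$ when $q=1$. On an $i$-string, with $m=n-2k$ and $x=(\lambda+\rho)(h_i)$, set
$$A_i^{EV}(\lambda)f_i^{(k)}v=q_i^{m}\prod_{j=1}^k\frac{[x+m+j]_i}{[j-x]_i}\ f_i^{(n-k)}v.\tag{3}$$

We use two results of Etingof and Varchenko [EV, Sections 3 and 4.1], which extend [TV]. Their variable on $U[\mu]$ is our $\lambda+\mu$.

**(EV1)** The operators (3) satisfy the braid relations. That is, for a reduced word $w=s_{i_1}\cdots s_{i_l}$, the product
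$$A^{EV}_{i_1}(s_{i_2}\cdots s_{i_l}\cdot\lambda)\cdots A^{EV}_{i_l}(\lambda)$$
depends only on $w$.

**(EV2)** Let $q=1$, and let $u$ have weight $m$ in a finite-dimensional $\mathfrak{sl}_2$-module. If $x$ is a sufficiently large integer, then
$$f^{(x+m)}\operatorname{Sing}(\mathbf 1_\lambda\otimes u)=f^{(x)}\mathbf 1_\lambda\otimes A^{EV}(\lambda)u+\text{(terms of lower weight in }M_\lambda).$$

**Lemma 1.** *The braid relations remain true when (3) is multiplied by a scalar function $g((\alpha_i,\alpha_i),x,m)$.*

*Proof.* Take either reduced word for the longest element of a finite group $\langle s_i,s_j\rangle$. On $U[\mu]$ the scalars multiply to
$$\prod_\beta g\big((\beta,\beta),(\lambda+\rho)(\beta^\vee),\mu(\beta^\vee)\big),$$
where $\beta$ runs over the positive roots of the rank two subsystem. This is the same for both words. ∎

At $q=1$, the operator (1) equals (3) times $\Gamma(x+m+1)/\Gamma(x+1)$. Hence the $A_i$ satisfy the braid relations. Formula (1) also gives $A_i(s_i\cdot\lambda)A_i(\lambda)=1$. This defines the cocycle $A_w$.

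**Proof of Theorem C.** Consider the factor $[x+m+j]_i/[j-x]_i$ at $x=-m/2$. If $j\ne-m/2$, it is regular there with value $1$. If $j=-m/2$, it is identically $-1$.

Since $k+m=n-k\ge0$, the second case occurs for some $1\le j\le k$ exactly when $m$ is negative and even. Put $\epsilon(m)=-1$ for such $m$, and $\epsilon(m)=1$ otherwise. Then, on each weight space $U[\mu]$, the operator $\epsilon(m)q_i^{-m}A_i^{EV}(\lambda)$ is regular at $\lambda=-\rho-\mu/2$ and equals $\sigma_i$ there.

By Lemma 1 these rescaled operators satisfy the braid relations. Restrict such a relation to $U[\mu]$ and put $\lambda=-\rho-\mu/2$. Since
$$w\cdot(-\rho-\mu/2)=-\rho-w\mu/2,$$
every factor is regular and becomes the corresponding $\sigma_i$. So the $\sigma_i$ satisfy the braid relations, and clearly $\sigma_i^2=1$.

The quantum modules and the $\sigma_i$ are defined over $\mathbb Q(q)$. The relations therefore hold over every extension of that field, which is the setting of [BGL]. ∎

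From now on $q=1$.

## 3. The Laplacian

Proposition 2 below is a form of the identity in [Sl, Section 4]. We give a direct proof.

Let $z\mapsto\bar z$ be the linear anti-involution of $\mathfrak g$ that fixes $\mathfrak h$ and exchanges $e_i$ with $f_i$. By [Kac, Theorem 11.7]:

- the real form of $\mathfrak n$ has a basis of root vectors $z_a$ with $(z_a,\bar z_b)=\delta_{ab}$;
- $U$ has a positive definite Hermitian form, with orthogonal weight spaces, for which $z_a^\dagger=\bar z_a$.

Let $\beta_a=\sum_ib_{ai}\alpha_i$ be the root of $z_a$, and put $\kappa_a=\operatorname{ht}\beta_a$. In this section $a,b,m,u,v$ index this basis. Write $[z_a,z_b]=\sum_mc_{ab}^mz_m$, with real coefficients. Identify $\mathfrak h$ with $\mathfrak h^*$. Invariance of the form gives
$$[z_a,\bar z_b]=\delta_{ab}\beta_a-\sum_mc_{bm}^az_m-\sum_mc_{am}^b\bar z_m.\tag{4}$$

Put
$$Z_{avub}=\sum_mc_{av}^mc_{bu}^m,\qquad X_{avub}=\sum_mc_{am}^uc_{bm}^v.$$
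Both vanish unless $\beta_a+\beta_v=\beta_u+\beta_b$. By the Jacobi identity,
$$Z_{avub}=-([z_a,z_v],[\bar z_b,\bar z_u])=([z_a,\bar z_u],[z_v,\bar z_b])-([z_a,\bar z_b],[z_v,\bar z_u]).$$
Substituting (4) gives
$$Z_{avub}-X_{avub}+X_{avbu}+X_{vaub}-X_{vabu}=(\beta_a,\beta_v)(\delta_{au}\delta_{vb}-\delta_{ab}\delta_{uv}).\tag{5}$$

Consider the cochain space
$$C=\textstyle\bigwedge\mathfrak n^*\otimes S(\mathfrak g/\mathfrak b)\otimes U.$$
Let $\varepsilon_a$ be exterior multiplication by the covector dual to $z_a$. Let $\eta_a$ be $\kappa_a^{-1}$ times contraction with $z_a$, so that
$$\eta_a\varepsilon_b+\varepsilon_b\eta_a=\delta_{ab}/\kappa_a.$$
Write $S(\mathfrak g/\mathfrak b)=\mathbb C[y_a]$, where $y_a$ is the class of $\bar z_a$, and put $\partial_a=\partial/\partial y_a$. Give $C$ the positive definite product form for which $\varepsilon_a^\dagger=\eta_a$ and $y_a^\dagger=\partial_a$.

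Let $\pi_a$ be the action of $z_a$ on $U$, and define
$$B_a=-\sum_{u,v}c_{av}^u\,y_v\partial_u,\qquad L_a=-\sum_{u,v}c_{av}^u\,\kappa_v\,\varepsilon_v\eta_u,\qquad\nabla_a=L_a+B_a+\pi_a.$$
By (4), $B_a$ is the action of $z_a$ on $S(\mathfrak g/\mathfrak b)$. Since $\kappa_u=\kappa_a+\kappa_v$ whenever $c_{av}^u\neq0$,
$$\sum_a\varepsilon_aL_a=-\tfrac12\sum_{a,u,v} c_{av}^u\,\varepsilon_a\varepsilon_v\,\kappa_u\eta_u.$$
Hence the Chevalley–Eilenberg differential is $d_0=\sum_a\varepsilon_a\nabla_a$. All operator sums in this section have finitely many nonzero terms on each vector.

Put
$$\square=d_0d_0^\dagger+d_0^\dagger d_0,\qquad Q_m=\sum_{v,b}c_{vm}^b\,y_v\eta_b,\qquad P_i=\sum_ab_{ai}\,y_a\eta_a.$$

**Proposition 2.** *On $C[\mu]$,*
$$\square=\sum_a\kappa_a^{-1}\nabla_a^\dagger\nabla_a+\sum_mQ_m^\dagger Q_m+\sum_{i,j}(\alpha_i,\alpha_j)P_i^\dagger P_j+\sum_a(\mu,\beta_a)\,\eta_a^\dagger\eta_a.\tag{6}$$

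*Proof.* The anticommutation relation gives
$$\square=\sum_a\kappa_a^{-1}\nabla_a^\dagger\nabla_a+\sum_{a,b}\big(\varepsilon_a\nabla_a\nabla_b^\dagger\eta_b-\nabla_b^\dagger\varepsilon_a\eta_b\nabla_a\big).$$
From the definition of $L_a$, and by taking adjoints,
$$\eta_b\nabla_a=\nabla_a\eta_b-\sum_mc_{ab}^m\eta_m,\qquad\nabla_b^\dagger\varepsilon_a=\varepsilon_a\nabla_b^\dagger+\sum_mc_{ab}^m\varepsilon_m.$$
Substituting and renaming indices, we obtain
$$\square=\sum_a\kappa_a^{-1}\nabla_a^\dagger\nabla_a+\sum_{a,b}\varepsilon_a\Big(\Theta_{ab}(\nabla)+\sum_{u,m}c_{um}^ac_{um}^b\Big)\eta_b,\tag{7}$$
where, for any family of operators $Y_a$,
$$\Theta_{ab}(Y)=[Y_a,Y_b^\dagger]+\sum_mc_{bm}^aY_m+\sum_mc_{am}^bY_m^\dagger.$$
The families $L,B,\pi$ act on different tensor factors, so $\Theta(\nabla)=\Theta(L)+\Theta(B)+\Theta(\pi)$. Write $\mathrm{wt}_\wedge,\mathrm{wt}_S,\mathrm{wt}_U$ for the weights in the three factors.

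*The factor $U$.* By (4),
$$\Theta_{ab}(\pi)=\delta_{ab}(\beta_a,\mathrm{wt}_U).\tag{8}$$

*The symmetric factor.* The coefficient of $y_v\partial_u$ in $\Theta_{ab}(B)$ is $Z_{avub}-X_{avub}+X_{vaub}+X_{avbu}$. By (5),
$$\Theta_{ab}(B)=\delta_{ab}(\beta_a,\mathrm{wt}_S)+(\beta_a,\beta_b)\,y_b\partial_a+\sum_{u,v,m}c_{um}^ac_{vm}^b\,y_v\partial_u.\tag{9}$$

*The exterior factor.* Put $K=\kappa_a+\kappa_v$. In every nonzero term below, also $K=\kappa_u+\kappa_b$. The coefficient of $\varepsilon_v\eta_u$ in $\Theta_{ab}(L)$ is
$$\frac{\kappa_u\kappa_v}{K}Z_{avub}-(\kappa_u-\kappa_a)X_{avub}+\kappa_vX_{vaub}+\kappa_uX_{avbu}.\tag{10}$$
Write $\equiv$ for equality after multiplying by $\varepsilon_a\varepsilon_v\eta_u\eta_b$ and summing over all four indices. Under $\equiv$, each of the exchanges $a\leftrightarrow v$ and $u\leftrightarrow b$ changes the sign. The array $Z$ is antisymmetric under each exchange. Therefore
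$$\frac{\kappa_u\kappa_v}{K}Z_{avub}\equiv\frac K4Z_{avub},\qquad\kappa_vX_{vaub}\equiv-\kappa_aX_{avub},\qquad\kappa_uX_{avbu}\equiv-\kappa_bX_{avub}.$$
Using (5), we find that (10) is equivalent to
$$\frac K4(Z_{avub}-4X_{avub})\equiv\frac K4(\beta_a,\beta_v)(\delta_{au}\delta_{vb}-\delta_{ab}\delta_{uv})\equiv-\kappa_v(\beta_a,\beta_v)\delta_{ab}\delta_{uv}.$$
The operator $\kappa_v\varepsilon_v\eta_v$ counts occurrences of the covector dual to $z_v$, which has weight $-\beta_v$. Hence
$$\sum_{a,b}\varepsilon_a\Theta_{ab}(L)\eta_b=\sum_a\varepsilon_a(\beta_a,\mathrm{wt}_\wedge)\eta_a.\tag{11}$$

Now insert (8), (9) and (11) into (7). Since $\eta_aC[\mu]\subset C[\mu+\beta_a]$, the three weight terms sum to $\sum_a(\beta_a,\mu+\beta_a)\varepsilon_a\eta_a$. Using $\partial_uy_v=y_v\partial_u+\delta_{uv}$, the second sum in (7) becomes
$$\sum_{a,b}\varepsilon_a\Big(\sum_{u,v,m}c_{um}^ac_{vm}^b\,\partial_uy_v+(\beta_a,\beta_b)\,\partial_ay_b+\delta_{ab}(\mu,\beta_a)\Big)\eta_b.$$
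These are the last three terms of (6). ∎

## 4. Proof of Theorem B

Let $\mu$ be a dominant weight of $U$. Write
$$\gamma=\Lambda-\mu=\sum_i\gamma_i\alpha_i,\qquad\Sigma=\{i:\gamma_i>0\},\qquad J=\{i\in\Sigma:\mu(h_i)=0\}.$$

**Lemma 3.** *For vectors $(\omega_i)_{i\in\Sigma}$ in an inner product space, the expression*
$$\mathcal Q(\omega)=\sum_{i,j}(\alpha_i,\alpha_j)\gamma_i\gamma_j\langle\omega_i,\omega_j\rangle+\sum_i(\mu,\alpha_i)\gamma_i\|\omega_i\|^2$$
*is positive unless all $\omega_i$ vanish. In particular, $J$ is of finite type.*

*Proof.* Since $\mu+\gamma=\Lambda$,
$$\mathcal Q(\omega)=\sum_i(\Lambda,\alpha_i)\gamma_i\|\omega_i\|^2+\sum_{i<j}|(\alpha_i,\alpha_j)|\,\gamma_i\gamma_j\|\omega_i-\omega_j\|^2\ \ge0.$$
If this vanishes, then $\omega$ is constant on each connected component of $\Sigma$, and $\omega_i=0$ whenever $\Lambda(h_i)>0$.

Each component contains such an $i$. Indeed, $U[\mu]$ contains a nonzero vector $f_{i_1}\cdots f_{i_l}v_\Lambda$. Generators from different components commute, so we may let those from a chosen component act first. The first one does not kill $v_\Lambda$. Thus $\omega=0$.

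Taking scalar $\omega_i$ supported on $J$ shows that the matrix $((\alpha_i,\alpha_j))_{i,j\in J}$ is positive definite. ∎

By finite-dimensional Hodge theory, it suffices to show that every $\xi\in C[\mu]$ with $\square\xi=0$ has exterior degree zero.

**Step 1: the estimate.** All weights of $U$ are at most $\Lambda$. So in any monomial of $C[\mu]$, the roots labelling the exterior and symmetric variables have sum at most $\gamma$. In particular, only roots supported on $\Sigma$ occur, and
$$0\le\sum_ab_{ai}\,y_a\partial_a\le\gamma_i\qquad\text{on }C[\mu].$$

For $i\in\Sigma$, put $\theta_i=\sum_ab_{ai}\|\eta_a\xi\|^2$. The vector $\zeta=P_i\xi$ lies in $C[\mu]$. By Cauchy–Schwarz,
$$\|\zeta\|^2=\sum_ab_{ai}\langle\eta_a\xi,\partial_a\zeta\rangle\le\theta_i^{1/2}\Big(\sum_ab_{ai}\|\partial_a\zeta\|^2\Big)^{1/2}\le(\theta_i\gamma_i)^{1/2}\|\zeta\|.$$
Thus $\omega_i=P_i\xi/\gamma_i$ satisfies $\gamma_i\|\omega_i\|^2\le\theta_i$. Proposition 2 gives
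$$0=\sum_a\kappa_a^{-1}\|\nabla_a\xi\|^2+\sum_m\|Q_m\xi\|^2+\mathcal Q(\omega)+\sum_{i\in\Sigma}(\mu,\alpha_i)\big(\theta_i-\gamma_i\|\omega_i\|^2\big).$$
Every term is nonnegative. By Lemma 3,
$$Q_m\xi=0\ \text{ for all }m,\qquad P_i\xi=0\ \text{ for }i\in\Sigma,\qquad\theta_i=0\ \text{ for }i\in\Sigma\setminus J.\tag{12}$$
The last condition says that $\eta_b\xi=0$ unless $\beta_b$ is supported on $J$.

**Step 2: the remaining roots.** By Lemma 3, the subalgebra $\mathfrak g_J$ generated by $e_i,f_i$ for $i\in J$ is finite-dimensional and semisimple. Let $\mathfrak b_J\supset\mathfrak n_J$ be its standard Borel subalgebra and nilradical.

Regard each $\eta_b\xi$ as a polynomial function of the $y_v$, with values in $\bigwedge\mathfrak n^*\otimes U$. At a point $y$, put
$$z=\sum_{z_v\in\mathfrak n_J}y_vz_v,$$
and define a linear map $\varphi$ on $\mathfrak n_J$ by $\varphi(z_b)=(\eta_b\xi)(y)$.

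For $z_m\in\mathfrak n_J$, the equation $Q_m\xi=0$ says that $\varphi([z,z_m])=0$. For $i\in J$, the equation $P_i\xi=0$ says that $\varphi([\varpi_i^\vee,z])=0$, where $\varpi_i^\vee$ is the fundamental coweight of $\mathfrak g_J$. So $\varphi$ vanishes on $[\mathfrak b_J,z]$.

For generic $y$, the element $z$ is regular nilpotent in $\mathfrak g_J$. Its centralizer then has dimension $|J|$, so $[\mathfrak b_J,z]=\mathfrak n_J$ and $\varphi=0$. Hence $\eta_b\xi=0$ for every $b$, and $\xi$ has exterior degree zero.

This proves the vanishing. The formula for $m_\Lambda^\mu(t)$ follows because (2) is the Euler characteristic of $C[\mu]$, graded by degree in $y$. ∎

## 5. A basis of singular vectors at a dominant weight

Keep $\mu$, $\Sigma$ and $J$ as in Section 4. Let $\mathcal H\subset C^0[\mu]$ be the kernel of $d_0$. By Theorem B it has a basis $\xi_1,\dots,\xi_r$, homogeneous in $y$ of degrees $d_1\le\dots\le d_r$, with $m_\Lambda^\mu(t)=\sum_jt^{d_j}$. Evaluating (2) and its derivative at $t=1$ gives
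$$r=\dim U[\mu],\qquad\sum_jd_j=\sum_{\alpha\in\Delta^+}\sum_{k\ge1}\operatorname{mult}(\alpha)\dim U[\mu+k\alpha]=\deg D_\mu.\tag{13}$$

Let
$$\mathbb M=\mathcal U(\mathfrak g)/\mathcal U(\mathfrak g)\mathfrak n=\mathcal U(\mathfrak n^-)\otimes R$$
be the universal Verma module, graded by the weight in $\mathcal U(\mathfrak n^-)$. Its specialization at $\lambda$ is $M_\lambda$. Taking leading coefficients identifies $(\mathbb M\otimes U)^{\mathfrak n}[\mu]$ with $E_\mu$.

Ordered monomials in the $\bar z_a$ identify $\mathbb M$ with $\mathbb C[y_a]\otimes R$. Commuting $z_a$ through a monomial shows that it acts as $B_a$ plus terms of lower degree in $y$, whose coefficients have degree at most one in $\lambda$. So the weight $\mu$ cochain complex of $\mathbb M\otimes U$ is
$$\big(C[\mu]\otimes R,\ d=d_0+\delta\big).$$
Here $\delta$ strictly lowers the degree in $y$, has degree at most one in $\lambda$, and involves only the variables $\lambda(h_i)$ with $i\in\Sigma$.

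We apply the standard homological perturbation argument. Put $G=d_0^\dagger\square^{-1}$ in positive exterior degrees, and $G=0$ in degree zero.

**Lemma 4.** *The complex $(C[\mu]\otimes R,d)$ is exact in positive degrees. The vectors*
$$\hat\xi_j=\sum_{s=0}^{d_j}(-G\delta)^s\xi_j\qquad(1\le j\le r)\tag{14}$$
*form an $R$-basis of $(\mathbb M\otimes U)^{\mathfrak n}[\mu]$. Their values at any $\lambda$ form a basis of the singular vectors of weight $\lambda+\mu$ in $M_\lambda\otimes U$.*

*Proof.* Let $\Pi$ be the orthogonal projection onto $\mathcal H$. Then $d_0G+Gd_0=1-\Pi$, and $G$ preserves the degree in $y$. Hence
$$T=dG+Gd+\Pi=1+\delta G+G\delta$$
is invertible, because $T-1$ is nilpotent.

In positive degrees, $T=dG+Gd$ commutes with $d$. If $\xi$ is a cocycle of positive degree, then so is $T^{-1}\xi$, and $\xi=dGT^{-1}\xi$. This proves exactness.

In degree zero, $T=\Pi+Gd=1+G\delta$. If $d\xi=0$, then $T\xi\in\mathcal H\otimes R$. Conversely, suppose $T\xi\in\mathcal H\otimes R$. Then $Gd\xi$ lies in $(\mathcal H\cap\operatorname{im}d_0^\dagger)\otimes R=0$. So $Td\xi=dGd\xi=0$, and $d\xi=0$.

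Thus the kernel in degree zero is $(1+G\delta)^{-1}(\mathcal H\otimes R)$, which gives (14). The same proof works after specializing $\lambda$. ∎

Let $n_j\in E_\mu$ be the leading coefficient of $\hat\xi_j$. The $n_j$ form a basis of $E_\mu$. By (14), $\deg n_j\le d_j$, and $n_j$ involves only the $\lambda(h_i)$ with $i\in\Sigma$.

**Lemma 5.** *The determinant $\det(n_1,\dots,n_r)$ is a nonzero constant multiple of $D_\mu$. For all $g_j\in R$,*
$$\deg\sum_jg_jn_j=\max_j\,(\deg g_j+d_j).\tag{15}$$

*Proof.* Let $\mathbb M^\vee$ be the graded dual of $\mathcal U(\mathfrak n)$, tensored with $R$, with $\mathfrak n$-action $(z\phi)(u)=\phi(uz)$. The Shapovalov map $\mathbb M\to\mathbb M^\vee$ sends $v$ to the function $u\mapsto(\text{coefficient of }1\text{ in }uv)$. It is $\mathfrak n$-linear. By the Kac–Kazhdan formula [KK], its determinant in weight $-\nu$ is a nonzero constant times
$$\prod_{\alpha\in\Delta^+}\prod_{k\ge1}\chi_{\alpha,k}^{\ \operatorname{mult}(\alpha)\,\mathcal P(\nu-k\alpha)},$$
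where
$$\sum_\nu\mathcal P(\nu)e^{-\nu}=\mathcal D^{-1},\qquad\mathcal D=\prod_{\beta\in\Delta^+}(1-e^{-\beta})^{\operatorname{mult}(\beta)}.$$

The weight $\mu$ cochain complex of $\mathbb M^\vee\otimes U$ is exact in positive degrees, and evaluation at $1$ identifies its $H^0$ with $U[\mu]\otimes R$. To see this, filter $U$ by the height of $\Lambda-\mathrm{wt}$. The filtration is finite on this complex, and $\mathfrak n$ acts trivially on the successive quotients of $U$. For a trivial module the assertion is the graded dual of the exactness of the standard resolution $\mathcal U(\mathfrak n)\otimes\bigwedge\mathfrak n\to\mathbb C$.

Augment the complexes of $\mathbb M\otimes U$ and $\mathbb M^\vee\otimes U$ by their $H^0$. We obtain two finite exact complexes of free $R$-modules of finite rank. The Shapovalov map is a chain map between them and is an isomorphism over $\mathbb K$. On $H^0$ it is the leading coefficient map.

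By multiplicativity of determinants in exact sequences, $\det(n_1,\dots,n_r)$ equals the alternating product of the determinants on the cochain groups, up to a unit of $R$. The exponent of the factor indexed by $(\alpha,k)$ in that product is
$$\operatorname{mult}(\alpha)\,[e^\mu]\big(\mathcal D\cdot e^{-k\alpha}\mathcal D^{-1}\cdot\operatorname{ch}U\big)=\operatorname{mult}(\alpha)\dim U[\mu+k\alpha].$$
This proves the first assertion.

By (13), the determinant has degree $\sum_jd_j$. So the homogeneous parts of degree $d_j$ of the $n_j$ have nonzero determinant. They are therefore independent over $R$, which gives (15). ∎

## 6. Weyl symmetry and the proof of Theorem A

The cocycle $A_w$ defines a semilinear action of $W$ on $U\otimes\mathbb K$ by
$$(w*v)(w\cdot\lambda)=A_w(\lambda)v(\lambda).$$
Every scalar in (1) on $U[\mu]$ is a rational function of degree $n-2k=\mu(h_i)$. Hence
$$\deg(w*v)=\deg v+\operatorname{ht}(\mu-w\mu)\qquad(v\in U[\mu]\otimes\mathbb K).\tag{16}$$

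The next lemma extends the symmetries of [GR] to Kac–Moody algebras, by reduction to rank one.

**Lemma 6.** *For every weight $\mu$ of $U$ and every $w\in W$, we have $w*E_\mu=E_{w\mu}$. If the singular vectors attached to some elements of $E_\mu$ are linearly independent at every $\lambda$, then so are those attached to their images.*

*Proof.* It suffices to treat $w=s_i$. Let $\mathfrak s=\langle e_i,h_i,f_i\rangle$, and let $\mathfrak m\subset\mathfrak n^-$ be the sum of the root spaces other than $\mathbb Cf_i$. By the Poincaré–Birkhoff–Witt theorem, as an $\mathfrak s$-module,
$$\mathbb M\otimes U=(\mathbb C[f_i]\otimes R)\otimes V,\qquad V=\mathcal U(\mathfrak m)\otimes U.$$
Here $\mathfrak s$ acts on $\mathcal U(\mathfrak m)$ by the adjoint action, which is locally finite. Choose a basis of $V$ made of $i$-strings. For a string with top vector $v$ and $h_iv=nv$, put
$$S_{v,k}=\sum_{s=0}^k\frac{p_k(x)}{p_s(x)}\,f_i^{(s)}1\otimes e_i^sf_i^{(k)}v\qquad(0\le k\le n),$$
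where $x=(\lambda+\rho)(h_i)$.

We have $e_if_i^{(s)}1=(x-s)f_i^{(s-1)}1$. It follows that $e_iS_{v,k}=0$, and that a vector in $\ker e_i$ is determined by its term with $s=0$. The term with $s=k$ in $S_{v,k}$ is nonzero and independent of $\lambda$. Distinct pairs $(v,k)$ lie in different summands or different weights. So the $S_{v,k}$ form an $R$-basis of $\ker e_i$ and are independent at every $\lambda$.

Define a semilinear involution of $\ker e_i$ by
$$\tau\big(g(\lambda)S_{v,k}\big)=g(s_i\cdot\lambda)\,S_{v,n-k}.$$
It sends weight $\mu$ to weight $s_i\mu$ and preserves independence at every $\lambda$.

Let $\xi\in(\mathbb M\otimes U)^{\mathfrak n}[\mu]$, and let $\lambda$ be such that $x$ is a sufficiently large integer. Embed $M_{s_i\cdot\lambda}$ in $M_\lambda$ by $\mathbf 1_{s_i\cdot\lambda}\mapsto f_i^x\mathbf 1_\lambda$. Then
$$f_i^{\,x+\mu(h_i)}\,\xi(\lambda)=(\tau\xi)(s_i\cdot\lambda).\tag{17}$$
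It suffices to check this for each $S_{v,k}$ occurring in $\xi$. By (EV2), both sides then lie in $M_{s_i\cdot\lambda}\otimes U$, are killed by $e_i$, and have first term
$$\mathbf 1_{s_i\cdot\lambda}\otimes p_{n-k}(-x)f_i^{(n-k)}v.$$
That term determines the vector, because $-x-s\ne0$ for all $s\ge1$.

For $j\neq i$, the operator $e_j$ commutes with $f_i$, so it kills the left side of (17). Thus the polynomial $e_j\tau\xi$ vanishes on infinitely many parallel hyperplanes, and is zero. Hence $\tau\xi$ is singular.

The leading coefficient is obtained by taking the term with $s=0$ and applying the augmentation $V\to U$. The augmentation is $\mathfrak s$-linear, so it commutes with $A_i$. By (1), $\tau$ therefore acts on leading coefficients as $s_i*$. ∎

**Lemma 7.** *For a dominant weight $\mu$ of $U$, the module $E_\mu$ has a basis $n_1',\dots,n_r'$ fixed by the stabilizer $W_\mu$, such that*
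$$\deg n_j'=d_j,\qquad n_j'\in n_j+\sum_{d_l<d_j}Rn_l.$$

*Proof.* Let $i\in J$ and $x=(\lambda+\rho)(h_i)$. In a string basis of $U[\mu]$, the operator $A_i$ is diagonal with entries $p_k(-x)/p_k(x)$. So $A_i=1$ on the hyperplane $x=0$, which is fixed pointwise by the dot action of $s_i$. By Lemma 6 we can write
$$s_i*n_j-n_j=\sum_lg_ln_l,\qquad g_l\in R,$$
and this vector vanishes on $x=0$.

No $\chi_{\alpha,k}$ with $k\ge1$ is proportional to $x$. By Lemma 5, the $n_l$ are therefore independent at a generic point of that hyperplane. So $x$ divides every $g_l$. By (16) the left side has degree at most $d_j$. Now (15) gives $g_l=0$ unless $d_l<d_j$.

It follows that each submodule $\sum_{d_l<d_j}Rn_l$ is stable under $W_J=\langle s_i:i\in J\rangle$, and that $W_J$ fixes $n_j$ modulo this submodule. The group $W_J$ is finite by Lemma 3. Put
$$n_j'=\frac1{|W_J|}\sum_{w\in W_J}w*n_j.\tag{18}$$
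These vectors have the stated triangular form, so they are a basis. They have degrees $d_j$ by (15) and (16). They are $W_J$-invariant and still involve only the $\lambda(h_l)$ with $l\in\Sigma$.

The group $W_\mu$ is generated by the $s_i$ with $\mu(h_i)=0$ [Kac, Proposition 3.12]. It remains to treat such an $i$ outside $\Sigma$. In the equation
$$0=\Lambda(h_i)+\sum_{l\in\Sigma}\gamma_l\,(-\alpha_l(h_i))$$
all summands are nonnegative. So $i$ is not joined to $\Sigma$, and $n_j'(s_i\cdot\lambda)=n_j'(\lambda)$. Also $U[\mu+\alpha_i]=0$, so every $i$-string through $U[\mu]$ has $n=0$, and $A_i=1$ there. Hence $s_i*n_j'=n_j'$. ∎

**Lemma 8.** *For every weight $\mu$ of $U$, the determinant of $A_i(\lambda):U[\mu]\to U[s_i\mu]$ in constant bases is a nonzero constant times $D_{s_i\mu}(s_i\cdot\lambda)/D_\mu(\lambda)$.*

*Proof.* The reflection $s_i$ permutes $\Delta^+\setminus\{\alpha_i\}$. For these roots,
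$$\chi_{s_i\alpha,k}(s_i\cdot\lambda)=\chi_{\alpha,k}(\lambda),\qquad\ell_{s_i\mu}(s_i\alpha,k)=\ell_\mu(\alpha,k).$$
So the ratio is a constant times
$$\prod_{j\ge1}\frac{(j+x)^{\ell_{s_i\mu}(\alpha_i,j)}}{(j-x)^{\ell_\mu(\alpha_i,j)}}.$$
The weight sets of the $i$-strings on the line $\mu+\mathbb Z\alpha_i$ are nested. Hence $\ell_\mu(\alpha_i,j)$ is the number of strings in a string basis that meet both $\mu$ and $\mu+j\alpha_i$. The same holds for $s_i\mu$. The displayed product is therefore the product of the scalars in (1). ∎

**Proof of Theorem A.** Every weight of $U$ is $W$-conjugate to a unique dominant weight. For each dominant weight $\mu$ of $U$, choose a basis $u_1,\dots,u_r$ of $U[\mu]$ and define
$$N(\lambda)\,\bar wu_j=(w*n_j')(\lambda)\qquad(w\in W).\tag{19}$$
This is well defined. Indeed, $W_\mu$ fixes $n_j'$ by Lemma 7, and it fixes $u_j$ because $\bar s_i=1$ on $U[\mu]$ when $\mu(h_i)=0$.

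By Lemmas 6 and 7, the columns of $N_{w\mu}$ form a basis of $E_{w\mu}$. This gives (R1), (R4) and part 1.

Definition (19) gives $w*(Nu)=N\bar wu$ for all $u\in U$, that is,
$$A_w(\lambda)N(\lambda)=N(w\cdot\lambda)\,\bar w.$$
This is (R3), with $a_w=\bar w$.

The change of basis from $n_j$ to $n_j'$ is unitriangular. So (R2) holds at dominant weights by Lemma 5, and then at all weights by Lemma 8. For the same reason, part 2 holds at dominant weights by Lemma 4. Lemma 6 carries its injectivity statement to all weights.

The degrees in part 3 follow from Lemma 7 and (16). By (16) and Lemma 6, it suffices to prove minimality for $w=1$. By (15), every element of $E_\mu$ of degree less than $d_j$ lies in $Rn_1+\dots+Rn_{j-1}$. So no $j$ such elements are independent over $R$. ∎

Formulas (14), (18) and (19) compute each $N_\mu$ by finite-dimensional linear algebra.

## 7. An example in indefinite type

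Take the Cartan matrix $\begin{pmatrix}2&-a\\-a&2\end{pmatrix}$ with $a\ge3$, and $(\alpha_i,\alpha_i)=2$. Let $\Lambda(h_1)=1$ and $\Lambda(h_2)=0$, and let $v$ be the highest weight vector. Put $\mu=\Lambda-\alpha_1-\alpha_2$.

On the span of $\varepsilon_1y_2v$ and $\varepsilon_2y_1v$, the first two terms of (6) vanish and
$$\square=\begin{pmatrix}2&-a\\-a&2\end{pmatrix}+\begin{pmatrix}a-1&0\\0&a-2\end{pmatrix}.$$
The first matrix is indefinite. The sum has determinant $a$ and is positive definite.

Here $m_\Lambda^\mu(t)=t^2$. With $\lambda_i=\lambda(h_i)$, the regularized singular vector is, up to a constant,
$$\lambda_2(\lambda_1+\lambda_2+a)\,\mathbf 1_\lambda\otimes f_2f_1v-a(\lambda_1+\lambda_2+a)\,f_2\mathbf 1_\lambda\otimes f_1v+\big((\lambda_2+a)f_1f_2-\lambda_2f_2f_1\big)\mathbf 1_\lambda\otimes v.$$
Its leading coefficient has degree $2$ and is proportional to $D_\mu=\chi_{\alpha_2,1}\,\chi_{\alpha_1+\alpha_2,1}$. The second factor comes from an imaginary root.
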